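\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage,hyperref}

\newcommand{\mb}{\mathbf}
\newcommand{\mc}{\mathcal}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\arsinh}{arsinh}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}

\title{Singularity formation for the $(3+1)$-dimensional Skyrme model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Co-rotational solutions of the classical $(3+1)$-dimensional Skyrme model are globally regular, and blowup has so far been proved only in higher dimensions. We show that the $(3+1)$-dimensional model does form singularities. For an open set of smooth, compactly supported, radial data of arbitrarily small energy, the solution remains hyperbolic up to a finite time $T$, while its gradient grows like $(T-t)^{-1}$. The blowup has an explicit self-similar profile and ends in a $C^{2/3}$ cusp. We also construct solutions which blow up at a single point. Their data approximate those of any smooth hyperbolic solution, for instance the Skyrmion, in $H^k\times H^{k-1}$ for every $k<\frac52$. This second construction works in all dimensions $d\geq2$ and applies to the Faddeev model.
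\end{abstract}

\maketitle

\section{Introduction}

Skyrme \cite{Sk} added a quartic term to the nonlinear sigma-model in order to keep localized pion fields from collapsing. For a map $\Psi$ from Minkowski space $(\R^{1+d},\eta)$, $\eta=\mathrm{diag}(-1,1,\dots,1)$, into the round sphere $(\Sp^n,h)$, his action is
\begin{equation}\label{action}
\int_{\R^{1+d}}\mc L\,dt\,dx,\qquad
\mc L=\tfrac12\tr S+\tfrac14\big((\tr S)^2-\tr S^2\big),\qquad S=\eta^{-1}\Psi^*h,
\end{equation}
where both coupling constants have been scaled to one. The physical model is the case $d=n=3$. The case $n=2$ is known as the Faddeev model. By a \emph{solution} we mean a classical solution of the Euler--Lagrange equations of \eqref{action}, which form a quasilinear system of wave equations.

The basic question about these equations is whether the quartic term prevents singularities. For co-rotational maps with $d=n=3$ it does, as was proved by Li \cite{Li}. For $d=n=5$ it does not. Chen, McNulty and Sch\"orkhuber \cite{CMS} established stable self-similar blowup for the quartic term alone, and McNulty \cite{M2} transferred their result to the full model. These results agree with the scaling of the quartic energy, which is subcritical for $d\leq 3$ and supercritical for $d\geq5$. In this paper we prove that, outside the co-rotational class, singularities form already in the physical model.

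\subsection{The hyperbolic regime}
Without co-rotational symmetry the equations can change type \cite{CB,W}. A blowup result is meaningful only if it takes place where the Cauchy problem is well posed. Let
\[
g:=\eta+\Psi^*h,\qquad D:=\det(1+S)=-\det g.
\]
We call a map, or a data set $\Psi[t]=(\Psi(t,\cdot),\pa_t\Psi(t,\cdot))$, \emph{hyperbolic} if $D>0$. Since $g$ is positive definite on the slices of constant $t$, this holds at a point if and only if
\begin{equation}\label{hyp}
|\mathsf v|^2+|\pa_t\Psi+\mathsf v^i\pa_i\Psi|^2<1\quad\text{for some }\mathsf v\in\R^d.
\end{equation}
For example, static maps and their Lorentz boosts are hyperbolic. We call data \emph{admissible} if they are smooth, hyperbolic, and equal to $(\mathrm{const},0)$ outside a compact set. Admissible data have a unique maximal smooth hyperbolic solution, and every $C^2$ solution with the same data agrees with it; see Proposition \ref{local}.

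\subsection{The main results}
A map is \emph{radial} if it depends only on $t$ and $r=|x|$. Radial maps are invariant under rotations of the domain, whereas co-rotational maps are equivariant.

\begin{theorem}\label{main}
Let $d=n=3$. There are radial admissible data $(f_0^*,f_1^*)$, whose energy can be taken arbitrarily small, and $\eps>0$ with the following property. If $(f_0,f_1)$ are radial admissible data with
\[
\|(f_0-f_0^*,f_1-f_1^*)\|_{H^6(\R^3)\times H^5(\R^3)}\leq\eps,
\]
then the maximal solution with $\Psi[0]=(f_0,f_1)$ has a finite lifespan $T$, and the following hold.
\begin{enumerate}[(i)]
\item We have $D\simeq1$ on $[0,T)\times\R^3$, and
\[
\|\pa\Psi(t,\cdot)\|_{L^\infty(\R^3)}\simeq\frac1{T-t}.
\]
\item The map $\Psi$ extends continuously to $t=T$. There is $r_*>0$ such that $\pa\Psi$ and $\pa^2\Psi$ are bounded outside every neighborhood of the sphere $\{t=T,\ r=r_*\}$.
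\item There are orthonormal vectors $\mb e,\mb f\in T_{\Psi(T,r_*)}\Sp^3$, constants $\kappa_1,\kappa_2,\kappa_3>0$ and a $C^1$ function $r(t)$ with $r(T)=r_*$ such that
\begin{equation}\label{profile}
\lim_{t\to T^-}(T-t)\,\pa_r\Psi\Big(t,\ r(t)+\kappa_1(T-t)^3\big(\xi+\tfrac13\xi^3\big)\Big)=\kappa_2\,\frac{\mb e+\xi\,\mb f}{1+\xi^2}
\end{equation}
locally uniformly in $\xi\in\R$, and
\begin{equation}\label{cusp}
\Psi(T,r)=\Psi(T,r_*)+\kappa_3|r-r_*|^{2/3}\,\mb f+O(|r-r_*|).
\end{equation}
\end{enumerate}
In particular, these data have no global $C^2$ solution.
\end{theorem}

The second result concerns singularities at a single point and requires no symmetry of the background.

\begin{theorem}\label{point}
Let $d,n\geq2$ and let $\bar\Psi$ be a smooth hyperbolic solution on $[-1,0]\times\R^d$. There are $\tau,\rho,\eps_0>0$ such that for each $\eps\in(0,\eps_0]$ there is a continuous map $\Psi_\eps:[-\eps\tau,0]\times\R^d\to\Sp^n$ with the following properties.
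\begin{enumerate}[(i)]
\item Away from the point $(0,0)$, $\Psi_\eps$ is a smooth hyperbolic solution. It equals $\bar\Psi$ for $|x|\geq4\eps\rho$.
\item For $-\tau\leq t\leq0$, $|x|\leq\rho$ and $(t,x)\neq(0,0)$, we have at the point $(\eps t,\eps x)$
\[
D\simeq1,\qquad |\pa\Psi_\eps|\simeq\frac1{|t|+|x_1|^{2/5}+x_2^2+\dots+x_d^2}.
\]
\item For every real $k\geq1$,
\[
\big\|\Psi_\eps[-\eps\tau]-\bar\Psi[-\eps\tau]\big\|_{H^k(\R^d)\times H^{k-1}(\R^d)}\lesssim_k\eps^{\frac d2+1-k}.
\]
\end{enumerate}
The implied constants are independent of $\eps$.
\end{theorem}

We add a few remarks.
\begin{itemize}
\item By Theorem \ref{point}, data leading to gradient blowup are dense among admissible data in the $H^k\times H^{k-1}$ distance for every $k<\frac d2+1$. This holds in every homotopy class. For $d=n=3$ one may also take for $\bar\Psi$ any smooth static solution, such as the Skyrmion.
\item These singularities are not shocks, since the first derivatives of $\Psi$ become unbounded. They are also not caused by $D$ reaching zero. For radial maps, two of the characteristic speeds differ by $2\sqrt D/(1+|\pa_r\Psi|^2)$, and these two speeds merge at the singularity.
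\item The scaling heuristic fails because the concentration occurs in only one spatial direction, and the quartic term is merely quadratic in the derivative along any single direction.
\item The stability in Theorem \ref{main} is with respect to radial perturbations. We make no claim about non-radial perturbations, nor about the stability of the solutions in Theorem \ref{point}.
\end{itemize}

\subsubsection{Discussion and related results}
For the co-rotational model in $d=3$, small data scattering is due to Geba, Nakanishi and Rajeev \cite{GNR}. Large data global regularity is due to Li \cite{Li}, with weaker regularity assumptions in \cite{GG}. Jeong \cite{J} recently proved global well-posedness and soliton resolution for all co-rotational data of finite energy. Our results show that this global regularity theory does not extend to general smooth hyperbolic data. The blowup results \cite{M1,CMS,M2} concern co-rotational maps in dimensions $d\geq5$ and rely on the supercriticality of the quartic energy.

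Outside of co-rotational symmetry, Crutchfield and Bell \cite{CB} found backgrounds on which hyperbolicity fails. Wong \cite{W} sharpened their analysis using the regular hyperbolicity of Christodoulou \cite{Ch}, and proved local well-posedness for almost stationary data. Our local theory is of the same kind. For the Faddeev model, global solutions are known for small data \cite{LLZ} and for certain classes of large data \cite{LZZ,LWW}. We know of no earlier proof of gradient blowup for either model in three space dimensions.

The mechanism is related to relativistic strings. If $|\pa_r\Psi|$ is large, the leading part of the radial Lagrangian is $\frac12(|\pa_r\Psi|^2-|\pa_t\Psi\wedge\pa_r\Psi|^2)$. This is Schild's Lagrangian \cite{Sch} for the string $r\mapsto\Psi(t,r)$ moving in the target. Strings are known to develop swallowtails in two space dimensions and stable instantaneous cusps in three \cite{NT,JNO}. These are the models for Theorems \ref{point} and \ref{main}, respectively, although we use no result about strings in the proofs.

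Describing a singular solution as a regular one composed with the inverse of a degenerating change of variables is the method of geometric blowup; see Alinhac \cite{Al}. Our radial coordinate is analogous to the energy variables of Bressan and Zheng \cite{BZ} for the variational wave equation, whose stable singularities have similar H\"older behavior \cite{BHY}. In contrast to that equation, our system remains quasilinear in the new variables and its energy degenerates. The parametrization in Section \ref{sec:point} is in the spirit of Leray's uniformization of the Cauchy problem at characteristic points \cite{Le}.

\subsection{Outline of the proof}

\subsubsection*{Comoving coordinates}
We parametrize the graph of a radial solution by $t$ and a coordinate $\sigma$ with $d\sigma\simeq(1+|\pa_r\Psi|^2)\,dr$, and we replace $\pa_r\Psi$ by its inverse stereographic projection $N\in\Sp^3$. This yields a first-order system which remains regular at the pole $N=-e_0$, where $|\pa_r\Psi|=\infty$. The Cauchy--Kovalevskaya theorem provides a reference solution passing through the pole. Because of a constraint, reaching the pole imposes exactly two conditions on the two variables $(t,\sigma)$. This is the reason for stability, and it uses that the target is three-dimensional.

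\subsubsection*{Uniform estimates}
The main difficulty is that the lines of constant $t$ become characteristic at the pole. As a result, the energy controls the highest derivative of $D$ only with the weight $|N+e_0|^2$. The worst error term in the energy identity has a null form structure. What is left of it after integration by parts is absorbed by a Morawetz-type estimate, which reflects that waves moving at the speed of light cross the singular layer quickly. The resulting bounds lose no derivatives and are independent of $\min|N+e_0|$. Brouwer's fixed point theorem then forces nearby solutions to reach the pole.

\subsubsection*{Blowup at a point}
For Theorem \ref{point} we treat a spatial variable as the evolution parameter and multiply the Hamiltonian constraint by the determinant of the principal symbol. The new system is analytic across the singular set, and the constraint forces the Jacobian of the parametrization to be a square.

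\subsection{Notation and conventions}
We write $\pa$ for the spacetime gradient, $x\lesssim y$ if $x\leq Cy$, and $x\simeq y$ if $x\lesssim y\lesssim x$. Differences and Sobolev norms of maps are taken in $\R^{n+1}\supset\Sp^n$. We identify $\Sp^3$ with the unit quaternions and the imaginary quaternions with $\R^3$, so that $[a,b]=2a\times b$. Vectors in $\R^4$ are written as $V=(V_0,\vec V)$, and $e_0,\dots,e_3$ is the standard basis. If $d\Psi$ has rank at most two, then
\begin{equation}\label{DL}
D=1+2\mc L.
\end{equation}

\section{First-order formulation}\label{sec:form}

\subsection{Local theory}
The following facts hold for all $d$ and $n$, and in both time directions. We derive them from the theory of symmetric hyperbolic systems in Appendix \ref{app}.

\begin{proposition}\label{local}
\begin{enumerate}[(i)]
\item Admissible data have a unique maximal smooth hyperbolic solution. If its lifespan $T$ is finite, then $|\pa\Psi|+|\pa^2\Psi|+D^{-1}$ is unbounded on $[0,T)\times\R^d$.
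\item A smooth hyperbolic solution on a truncated solid light cone coincides with every $C^2$ solution that has the same data on the base.
\item Let $k>\frac d2+2$ be an integer and let $T'<T$. Admissible data that are sufficiently close in $H^k\times H^{k-1}$ to those in (i) have lifespan greater than $T'$. The solution $\Psi[\cdot]$ depends continuously on the data in $C([0,T'],H^k\times H^{k-1})$.
\end{enumerate}
\end{proposition}

\begin{lemma}\label{glue}
Consider two smooth hyperbolic data sets on a shell $\rho_1\leq|x|\leq\rho_2$, with positions in a common convex coordinate chart. Then there is a smooth hyperbolic data set on the shell that equals the first near $|x|=\rho_1$ and the second near $|x|=\rho_2$. The construction preserves radial symmetry and smooth dependence on parameters.
\end{lemma}

\begin{proof}
Condition \eqref{hyp} is preserved if $\pa_t\Psi$ and $\mathsf v$ are multiplied by the same number in $[0,1]$, and it always holds if $\pa_t\Psi=0$. Divide the shell into three parts. In the first, cut off the velocity of the first data set. In the second, interpolate between the positions with zero velocity. In the third, turn on the velocity of the second data set.
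\end{proof}

\subsection{Comoving coordinates}
Until the end of Section \ref{sec:nonlin} we take $d=n=3$. For radial maps,
\begin{equation}\label{Drad}
D=1+|\pa_r\Psi|^2-|\pa_t\Psi|^2-|\pa_t\Psi\wedge\pa_r\Psi|^2.
\end{equation}
By \eqref{DL}, radial solutions in $\{r>0\}$ are the critical points of $\frac12\int Dr^2\,dr\,dt$.

Given a smooth radial hyperbolic solution, let $R(t,\sigma)>0$ satisfy $R_\sigma>0$ and
\begin{equation}\label{flow}
R_t=v:=-\frac{\pa_t\Psi\cdot\pa_r\Psi}{1+|\pa_r\Psi|^2}\Big|_{r=R}.
\end{equation}
Put $\Phi(t,\sigma):=\Psi(t,R(t,\sigma))$, and define the following functions of $(t,\sigma)$:
\begin{gather*}
q:=\Psi^{-1}\pa_r\Psi,\qquad \ell:=\frac1{1+|q|^2},\qquad w:=\frac{R_\sigma}\ell,\qquad p:=\frac D2,\\
V:=(v,\Phi^{-1}\Phi_t),\qquad H:=2\ell\,(1,q),\qquad N:=H-e_0.
\end{gather*}
Time derivatives of these functions are always taken at fixed $\sigma$. We have
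\begin{equation}\label{alg}
|N|=1,\qquad \ell=\tfrac14|H|^2=\tfrac12H_0=\tfrac12N\cdot H,\qquad
B:=(R_\sigma,\Phi^{-1}\Phi_\sigma)=\tfrac12wH,
\end{equation}
and the gradient of $\Psi$ is recovered from
\begin{equation}\label{recover}
\Psi^{-1}\pa_r\Psi=q=\frac{2\vec H}{|H|^2},\qquad \Psi^{-1}\pa_t\Psi=\vec V-vq.
\end{equation}
From now on the unknowns are $(V,N,p,w,R)$ with $|N|=1$ and $p,w,R>0$. The symbols $v=V_0$, $H=N+e_0$ and $\ell=\frac14|H|^2$ are abbreviations.

\begin{proposition}\label{system}
These variables satisfy the constraints
\begin{equation}\label{con}
c_1:=V\cdot H=0,\qquad c_2:=|V|^2+2p\ell-1=0,\qquad c_3:=R_\sigma-w\ell=0,
\end{equation}
and the equations
\begin{align}
\pa_t(wV)-\pa_\sigma(pN)&=wF,& F&:=-\tfrac2R\big(vV+p\ell(e_0-N)\big),\label{E1}\\
\pa_t(wH)-2\pa_\sigma V&=wG,& G&:=-2\,(0,\vec V\times\vec N),\label{E2}\\
w_t-w\ell p_t+vp_\sigma&=-\tfrac2Rwv,& R_t&=v.\label{E3}
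\end{align}
Conversely, a smooth solution of \eqref{con}--\eqref{E3} on a rectangle determines $\Phi$ up to a constant left factor. Near every point with $\ell>0$, the pair $(R,\Phi)$ parametrizes a radial hyperbolic solution with $D=2p$.
\end{proposition}

\begin{proof}
The constraint $c_1=0$ is \eqref{flow}, and $c_3=0$ is the definition of $w$. Computing $\det g$ in the coordinates $(t,\sigma)$ gives
\[
DB_0^2=(1-|V|^2)|B|^2+(V\cdot B)^2,
\]
which yields $c_2=0$. The $e_0$-component of \eqref{E2} reads $(w\ell)_t=v_\sigma$ and expresses $R_{\sigma t}=R_{t\sigma}$. The other components are the Maurer--Cartan equation for $\Phi^{-1}d\Phi$.

In an arbitrary parametrization $(R,\Phi)$ the action has the density
\[
L=R^2\,\frac{(1-|V|^2)|B|^2+(V\cdot B)^2}{2B_0},
\]
and $\Psi$ is critical if and only if $(R,\Phi)$ is. Where \eqref{con} holds,
\[
L_V=-R^2wV,\qquad L_B=R^2pN,\qquad L_R=2Rwp\ell.
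\]
A variation $\Phi\chi$ of $\Phi$ changes $\vec V$ by $\chi_t+2\vec V\times\chi$ and $\vec B$ by $\chi_\sigma+2\vec B\times\chi$. The cross products do not contribute, because the vector parts of $L_V$ and $L_B$ are parallel to $\vec V$ and $\vec B$. Hence the Euler--Lagrange equation is $\pa_tL_V+\pa_\sigma L_B=L_Re_0$, which is \eqref{E1}.

We next record two identities that follow from \eqref{E1}, \eqref{E2} and $|N|=1$ alone. The combinations $H\cdot\eqref{E1}+V\cdot\eqref{E2}$ and $2V\cdot\eqref{E1}+pN\cdot\eqref{E2}$, together with $(w\ell)_t=v_\sigma$, give
\begin{equation}\label{prop}
\begin{aligned}
w\pa_tc_1-\pa_\sigma c_2+2w_tc_1+\tfrac{2w}Rvc_1&=0,\\
w\pa_tc_2-2\pa_\sigma(pc_1)+2w_tc_2+\tfrac{4w}R(vc_2-p\ell c_1)&=-2\big(w_t-w\ell p_t+vp_\sigma+\tfrac2Rwv\big).
\end{aligned}
\end{equation}
The second identity proves \eqref{E3}. For the converse, integrate the Maurer--Cartan equation to obtain $\Phi$ and read the computation backwards.
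\end{proof}

\subsection{The reference solution}
The system \eqref{con}--\eqref{E3} makes sense also where $\ell=0$. We write $\mb n:=(N_1,N_2)$.

\begin{lemma}\label{ref}
There is an analytic solution $(V_*,N_*,p_*,w_*,R_*)$ of \eqref{con}--\eqref{E3} on a square $[-a_0,a_0]^2$ which equals $(e_3,-e_0,\frac12,1,1)$ at the origin. The derivative of $\mb n_*$ at the origin is
\[
\mb A=\frac23\begin{pmatrix}2&-1\\-1&2\end{pmatrix},
\]
and $\ell_*\simeq t^2+\sigma^2$ on the square.
\end{lemma}

\begin{proof}
On the line $(t,\sigma)=(2\lambda,\lambda)$ prescribe $w=1$, $p=\frac12$ and
\[
N=-\cos2\lambda\,e_0+\sin2\lambda\,e_1,\qquad V=\cos\lambda\,(\sin\lambda\,e_2+\cos\lambda\,e_3),\qquad R=1+\int_0^\lambda\sin^2\mu\,d\mu.
\]
Equations \eqref{E1}--\eqref{E3} are ten equations for ten scalar unknowns. The line has conormal $dt-2d\sigma$. An element of the kernel of the symbol at the origin satisfies
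\[
\dot w=\dot R=0,\qquad \dot V+2\dot pN+\dot N=0,\qquad \dot N+4\dot V=0,\qquad N\cdot\dot N=0,
\]
so it vanishes. The Cauchy--Kovalevskaya theorem therefore gives an analytic solution near the origin.

On the line we have $v=0$ and $\ell=\sin^2\lambda$, so $c_1=c_2=c_3=0$ there. By \eqref{prop}, $(c_1,c_2)$ solves a homogeneous linear system whose speeds at the origin are $\pm1$. The line is noncharacteristic for it, and thus $c_1=c_2=0$. Moreover, $\pa_tc_3=v_\sigma-(w\ell)_t=0$, so $c_3=0$.

At the origin the equations reduce to $w_t=0$, $N_t=2V_\sigma$ and $V_t=p_\sigma N+\frac12N_\sigma$. The data give $2N_t+N_\sigma=2e_1$ and $2V_t+V_\sigma=e_2$. It follows that $p_\sigma=0$, $N_t=\frac23(2e_1-e_2)$ and $N_\sigma=\frac23(2e_2-e_1)$. This proves the remaining claims for small $a_0$.
\end{proof}

\section{Uniform estimates}\label{sec:est}

In this section primes denote $t$-derivatives. Put
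\[
Y:=(V,N,p),\qquad J:=(w,R,Y,Y',Y''),
\]
and let $J_0$ be the value of $J$ for the reference solution at the origin. The point of the following proposition is that its constants do not depend on $\min\ell$.

\begin{proposition}\label{apriori}
For every $K\geq1$ there are $\theta_0,C>0$ such that the following holds. Let $0<a\leq\theta\leq\theta_0$ and $0<t_1-t_0\leq a^3$. Consider a smooth solution of \eqref{con}--\eqref{E3} on $\mc R=[t_0,t_1]\times[-a,a]$ such that
\begin{enumerate}[(a)]
\item $\ell>0$ and $|J-J_0|\leq\theta$ on $\mc R$,
\item $|w_\sigma|+|Y'''|\leq K$ for $t=t_0$, and $|Y'''|\leq K$ for $\sigma=\pm a$.
\end{enumerate}
Then $\|Y\|_{C^2(\mc R)}+\|w\|_{C^1(\mc R)}\leq C$, and on $\mc R$
\begin{equation}\label{holder}
|J(t,\sigma)-J(t_0,\sigma)|\leq C(t-t_0)^{1/6}.
\end{equation}
\end{proposition}

The proof occupies this section. Implied constants depend only on $K$, and $\theta_0\leq\frac14$ is taken small depending on $K$. The symbol $\phi(J)$ stands for any smooth function on the ball $|J-J_0|\leq\frac14$ that does not depend on the solution. We set
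\begin{gather*}
\delta:=|H|=2\sqrt\ell,\qquad P:=p''',\qquad y:=N\cdot V''',\\
E:=1+|V'''|^2+|N'''|^2,\qquad z:=1+y^2+\ell^2P^2.
\end{gather*}

\subsection{Pointwise bounds}
We take the scalar products of \eqref{E1} and \eqref{E2} with $N$, and use $N\cdot V=-v$ and \eqref{E3}. With $\gamma:=(1-v^2)^{-1}$ we find
\begin{equation}\label{side}
\begin{aligned}
w'&=w\gamma(\ell p'-vN\cdot V')+wk_1,\\
p_\sigma&=w\gamma(N\cdot V'-v\ell p')+wk_2,\\
N\cdot V_\sigma&=\ell w'.
\end{aligned}
\end{equation}
Here $k_1=\gamma v(N\cdot F-2/R)$ and $k_2=-vk_1-N\cdot F$. Since $2p\ell=1-|V|^2$, we may and do regard $F,k_1,k_2$ as smooth functions of $(V,N,R)$ only. The same constraint gives
\[
2\ell p'=-2V\cdot V'-pN_0'.
\]
Insert this into \eqref{side}, and then solve \eqref{E1} for $N_\sigma$ and \eqref{E2} for $V_\sigma$. This shows that $\ell p'$, $w'/w$ and $Y_\sigma/w$ are affine functions of $(V',N')$ with coefficients depending smoothly on $(Y,R)$.

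Consequently $w'$, $w''$, $Y_\sigma$, $Y'_\sigma$ and $\pa_t\pa_\sigma\log w$ are of the form $\phi(J)$. By (b), $w_\sigma$ is bounded, and hence so is $Y_{\sigma\sigma}$. This proves the first assertion of Proposition \ref{apriori}. Differentiating the affine expressions twice in $t$, we also obtain
\begin{equation}\label{top}
\ell|P|+|J_\sigma|\lesssim E^{1/2},\qquad z\lesssim E,\qquad |w'''|\lesssim z^{1/2},
\end{equation}
where the last bound comes from the first line of \eqref{side}. All components of $J'$ other than $P$ are $O(E^{1/2})$.

Next we describe $\delta$. Since $N_t$ and $N_\sigma$ are smooth functions of $J$,
\begin{equation}\label{Dn}
|\nabla_{t,\sigma}\mb n-\mb A|\lesssim\theta,
\end{equation}
so $\mb n$ is bi-Lipschitz on $\mc R$. We have $\delta\leq\theta$ and $H_0=\frac12\delta^2$. From $V\cdot H=0$ and $|V-e_3|\leq\theta$ we get $|H_3|\leq\theta\delta$. Therefore
\begin{equation}\label{ndelta}
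|\mb n|\simeq\delta.
\end{equation}
Let $\delta$ attain its minimum $\bar\delta>0$ over $\mc R$ at $(\bar t,\bar\sigma)$, and put
\[
s(t):=\bar\delta+|t-\bar t|,\qquad \zeta:=\ell_\sigma=\tfrac12H\cdot N_\sigma.
\]
Since $|\mb n(t,\sigma)-\mb n(\bar t,\bar\sigma)|\leq2\delta(t,\sigma)$ and $\delta$ is Lipschitz, we have $\delta\simeq s+|\sigma-\bar\sigma|$. Furthermore, $|\zeta|\lesssim\delta$ and
\[
\zeta_\sigma=\tfrac12\big(|N_\sigma|^2+H\cdot N_{\sigma\sigma}\big)\simeq1.
\]
Thus $|\sigma-\bar\sigma|\lesssim|\zeta(t,\sigma)|+|\zeta(t,\bar\sigma)|\lesssim|\zeta|+s$. Altogether,
\begin{equation}\label{geom}
\delta\simeq s+|\sigma-\bar\sigma|\simeq s+|\zeta|,\qquad s\leq2\theta,\qquad \int_{t_0}^{t_1}s^{-2/3}\,dt\lesssim1.
\end{equation}

\subsection{The energy identity}

\begin{lemma}\label{energy}
There are functions $I_0=O(E^{1/2})$ and $I_1=O(E+P^2)$ such that
\[
\pa_t\big(w|V'''|^2+\tfrac12wp|N'''|^2+I_0\big)=\pa_\sigma I_1+O\big(E+z/\delta\big).
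\]
\end{lemma}

\begin{proof}
Call an expression \emph{negligible} if it has the form $\pa_tI_0+\pa_\sigma I_1+O(E+z/\delta)$ with $I_0,I_1$ as in the statement. We first identify two kinds of negligible terms containing $P$.

\emph{Terms $P\phi(J)$.} Let $\tilde\phi$ be a primitive of $\phi$ with respect to the variable $p''$. Then $P\phi(J)=\pa_t\tilde\phi(J)+O(E^{1/2})$, which is negligible.

\emph{Terms $wP\,b\cdot N'''$, where $b$ is a smooth function of $(V,N,N')$.} The derivatives $b_t$ and $b_\sigma$ are bounded. Differentiating \eqref{E2} twice gives
\[
wN'''=2V''_\sigma-w'''H+\phi(J).
\]
The last term was just treated. By \eqref{top}, the second contributes $O(\delta|P|z^{1/2})=O(z/\delta)$. For the first we write
\[
P\,b\cdot V''_\sigma=\pa_t(p''b\cdot V''_\sigma)-\pa_\sigma(p''b\cdot V''')+p''_\sigma\,b\cdot V'''-p''\big(b_t\cdot V''_\sigma-b_\sigma\cdot V'''\big),
\]
which is negligible by \eqref{top}.

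Now let $\Pi:=pN$. Applying $\pa_t^3$ to \eqref{E1} and \eqref{E2}, we obtain
\[
wV^{(4)}+w^{(4)}V=\Pi'''_\sigma+O(E^{1/2}),\qquad wN^{(4)}+w^{(4)}H+\varrho=2V'''_\sigma,
\]
where
\[
\varrho:=4w'''N'+6w''N''+4w'N'''-(wG)'''=O(E^{1/2}).
\]
Multiply the first equation by $2V'''$, multiply the second by
\[
\Pi'''=PN+pN'''+3(p''N'+p'N''),
\]
and add. The right-hand sides give $2\pa_\sigma(V'''\cdot\Pi''')+O(E)$. On the left,
\[
2wV'''\cdot V^{(4)}+wpN'''\cdot N^{(4)}=\pa_t\big(w|V'''|^2+\tfrac12wp|N'''|^2\big)+O(E).
\]
It remains to show that the other four terms on the left are negligible.

(1) \emph{The term $w^{(4)}\psi$, where $\psi:=2V\cdot V'''+H\cdot\Pi'''$.} The constraint $c_2=0$ reads $|V|^2+H\cdot\Pi=1$. As $N'\cdot\Pi=0$, its derivative is $2V\cdot V'+H\cdot\Pi'=0$. Two more derivatives give
\[
\psi=-6V'\cdot V''-2N'\cdot\Pi''-N''\cdot\Pi'.
\]
This expression does not contain $p''$, because $N'\cdot N=0$. Hence $\psi=O(1)$ and $\psi'=O(E^{1/2})$, and so $w^{(4)}\psi=\pa_t(w'''\psi)+O(E)$.

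(2) \emph{The term $wPN\cdot N^{(4)}$.} Since $|N|=1$, it equals $-wP(4N'\cdot N'''+3|N''|^2)$, which is a sum of terms of the two kinds above.

(3) \emph{The term $3w(p''N'+p'N'')\cdot N^{(4)}$.} It is negligible because it equals
\[
\pa_t\big(3w(p''N'+p'N'')\cdot N'''\big)-3wPN'\cdot N'''+O(E).
\]

(4) \emph{The term $\Pi'''\cdot\varrho=PN\cdot\varrho+O(E)$.} We have $N\cdot N'=0$ and $N\cdot N'''=-3N'\cdot N''$. The terms of $(wG)'''$ that contain $w'''$ or $V'''$ are orthogonal to $N$. Therefore
\[
N\cdot\varrho=2w\,\vec N\cdot(\vec V\times\vec N''')+\phi(J),
\]
and $PN\cdot\varrho$ is again a sum of terms of the two kinds above.
\end{proof}

\subsection{A Morawetz-type estimate}
The energy does not control the error $z/\delta$. We absorb it with a multiplier adapted to \eqref{geom}.

\begin{lemma}\label{mor}
There are Lipschitz functions $I_2=O(\theta^{1/2}E)$ and $I_3=O(s^{-2/3}E)$, and constants $c,C>0$ depending only on $K$, such that almost everywhere in $\mc R$
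\[
\pa_tI_2+c\,\frac z\delta\leq\pa_\sigma I_3+Cs^{-2/3}E.
\]
\end{lemma}

\begin{proof}
Insert the first line of \eqref{side} into the third, and apply $\pa_t^3$ to the second and third lines. Using \eqref{top} and $\ell'=O(\delta)$, we get
\[
P_\sigma=w\gamma(y'-v\ell P')+O\big(E^{1/2}+\delta|P|\big),\qquad
y_\sigma=w\gamma\ell(\ell P'-vy')+O(E^{1/2}).
\]
Multiply these equations by $\ell^2P$ and $y$, respectively, and add. The result is
\begin{equation}\label{zid}
\tfrac12z_\sigma=\ell\zeta P^2+\pa_tZ+O(E),\qquad
Z:=w\gamma\ell\big(\ell Py-\tfrac v2(y^2+\ell^2P^2)\big)=O(\ell E).
\end{equation}
Define
\[
m:=\frac s{s+\zeta^2}\arsinh\frac\zeta s.
\]
Then $m\zeta\geq0$ and $|m|\lesssim|\log s|$. The partial derivatives of $m$ as a function of $(s,\zeta)$ are
\begin{align*}
\frac{\pa m}{\pa\zeta}&=\frac1{\sqrt{s^2+\zeta^2}}-\frac{\zeta^2}{(s+\zeta^2)\sqrt{s^2+\zeta^2}}-\frac{2s\zeta\arsinh(\zeta/s)}{(s+\zeta^2)^2}=\frac1{\sqrt{s^2+\zeta^2}}+O\Big(\frac{|\log s|}{\sqrt s}\Big),\\
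\frac{\pa m}{\pa s}&=\frac{\zeta^2\arsinh(\zeta/s)}{(s+\zeta^2)^2}-\frac\zeta{(s+\zeta^2)\sqrt{s^2+\zeta^2}}=O\Big(\frac{|\log s|}{s+\zeta^2}\Big).
\end{align*}
Recall that $\ell\simeq s^2+\zeta^2$, $\zeta_\sigma\simeq1$ and $|s'|+|\zeta'|\lesssim1$. Hence
\[
m_\sigma\geq\frac{2c}\delta-Cs^{-2/3},\qquad |m|+\ell|m'|\lesssim s^{-2/3},\qquad \ell|m|\lesssim s|\log s|\lesssim\theta^{1/2}.
\]
Multiplying \eqref{zid} by $m$ gives
\[
\pa_t(mZ)+\tfrac12m_\sigma z+m\zeta\ell P^2=\tfrac12\pa_\sigma(mz)+m'Z+O(|m|E).
\]
The third term on the left is nonnegative. The claim follows with $I_2=mZ$ and $I_3=\frac12mz$.
\end{proof}

\subsection{Proof of Proposition \ref{apriori}}
Add $\Lambda$ times the inequality of Lemma \ref{mor} to the identity of Lemma \ref{energy}, with $\Lambda=\Lambda(K)$ so large that the error $O(z/\delta)$ is absorbed. For $\theta_0$ small and $C_0=C_0(K)$ large, the density
\[
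\mc E:=w|V'''|^2+\tfrac12wp|N'''|^2+I_0+\Lambda I_2+C_0
\]
satisfies $\mc E\simeq E$. By (b), the boundary terms at $\sigma=\pm a$ are $O(s^{-2/3})$. Therefore
\[
\frac d{dt}\int_{-a}^a\mc E\,d\sigma\lesssim s^{-2/3}\Big(1+\int_{-a}^a\mc E\,d\sigma\Big).
\]
Gr\"onwall's inequality, (b) and \eqref{geom} yield $\int_{-a}^aE\,d\sigma\lesssim1$ on $[t_0,t_1]$.

Fix $t>t_0$ and let $f:=J(t,\cdot)-J(t_0,\cdot)$. By \eqref{top}, both $J_\sigma$ and $(\ell J)'$ are bounded in $L^2(-a,a)$. Since $\ell'$ is bounded, it follows that
\[
\|f_\sigma\|_{L^2}\lesssim1,\qquad \|\ell(t,\cdot)f\|_{L^2}\lesssim t-t_0.
\]
Let $\lambda:=(t-t_0)^{1/3}\leq a$. Every subinterval of $[-a,a]$ of length $\lambda$ contains an interval of length $\lambda/4$ on which $|\sigma-\bar\sigma|\geq\lambda/4$. On the latter we have $\ell\gtrsim\lambda^2$ by \eqref{geom}, so it contains a point with $|f|\lesssim\lambda^{-5/2}(t-t_0)=\lambda^{1/2}$. The oscillation of $f$ on the larger interval is $O(\lambda^{1/2})$ as well. This proves \eqref{holder}. \qed

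\section{The nonlinear time evolution}\label{sec:nonlin}

We now prove Theorem \ref{main}. It is convenient to let the reference solution blow up at $t=0$ and to pose the data at a time $t_0<0$.

\subsection{Extension of the reference solution}
Let $\Phi_*$ be the map associated with the solution of Lemma \ref{ref}, normalized by $\Phi_*(0,0)=1$. Since $\pa_\sigma R_*\simeq t^2+\sigma^2$, the map $(t,\sigma)\mapsto(t,R_*)$ is a homeomorphism onto a neighborhood of $(0,1)$, and a diffeomorphism away from the origin. We thus obtain a continuous radial map $\Psi_{\rm loc}$ near $\Sigma:=\{t=0,\ r=1\}$ which is a smooth hyperbolic solution off $\Sigma$. By \eqref{recover},
\begin{equation}\label{third}
|\pa_r\Psi_{\rm loc}(0,r)|\lesssim|r-1|^{-1/3}.
\end{equation}

Let $\rho>0$ be small. Lemma \ref{glue} provides radial admissible data that equal $\Psi_{\rm loc}[0]$ for $\rho\leq|r-1|\leq2\rho$, and equal $(1,0)$ for $|r-1|\leq\rho/2$ and for $|r-1|\geq3\rho$. Their solution exists for $|t|\leq\tau$, for some $\tau\in(0,\rho/4]$. By Proposition \ref{local}(ii) it agrees with $\Psi_{\rm loc}$ near $|r-1|=\frac32\rho$. Let $\Psi_*$ be this solution for $|r-1|\geq\frac32\rho$, and let $\Psi_*=\Psi_{\rm loc}$ elsewhere. Then $\Psi_*$ is a smooth hyperbolic solution on $([-\tau,\tau]\times\R^3)\setminus\Sigma$. We will take
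\[
(f_0^*,f_1^*):=\Psi_*[t_0]
\]
with $t_0<0$ close to zero.

These data have small energy. Indeed, by \eqref{Drad} and $D>0$, the energy density satisfies
\[
\tfrac12\big(|\pa_t\Psi|^2+|\pa_r\Psi|^2+|\pa_t\Psi\wedge\pa_r\Psi|^2\big)\leq1+|\pa_r\Psi|^2.
\]
The interpolation in Lemma \ref{glue} joins values at distance $O(\rho^{2/3})$ over a length comparable to $\rho$. So \eqref{third} holds for $\Psi_*$, uniformly in $\rho$, and
\[
\int_{|r-1|\leq4\rho}(1+|\pa_r\Psi_*|^2)\,dr\lesssim\rho^{1/3}\qquad\text{at }t=0.
\]
This integral is continuous in $t$, because its integrand equals $w_*\,d\sigma$ near $\Sigma$. The energy of $\Psi_*[t_0]$ is therefore $O(\rho^{1/3})$ for small $|t_0|$.

We fix $\rho$ and choose the other parameters in the following order. First,
\[
K:=1+\max_{[-a_0,a_0]^2}\big(|\pa_\sigma w_*|+|\pa_t^3Y_*|\big).
\]
Second, $\theta\leq\theta_0(K)$ is small. Third, $a\leq\min\{\theta,a_0\}$ is so small that $|J_*-J_0|\leq\theta/4$ on $[-a,a]^2$, and that $\Psi_*=\Psi_{\rm loc}$ near the image of this square. We put
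\[
b:=\tfrac14\min_\pm|R_*(0,\pm a)-1|>0.
\]
Fourth, $|t_0|$ is small depending on all of these; in particular, $|t_0|\leq\min\{a^3/2,b/4\}$. Finally, $\eps$ is small depending also on $t_0$.

\subsection{The perturbed solution}
Let $\Psi$ be the maximal solution on $[t_0,T)$ whose data at $t_0$ are radial, admissible and $\eps$-close to $\Psi_*[t_0]$ in $H^6\times H^5$. It is radial by uniqueness.

We first control $\Psi$ in the exterior region
\[
\Omega:=\{|t|\leq|t_0|,\ |r-1|\geq3b\}.
\]
By Lemma \ref{glue}, we can modify $\Psi_*[0]$ in $\{|r-1|\leq b/2\}$ to obtain admissible data. For small $|t_0|$, their solution $\tilde\Psi$ exists for $|t|\leq|t_0|$ and equals $\Psi_*$ for $|r-1|\geq b$. Use a fixed cutoff in a chart to join $\tilde\Psi[t_0]$ on $\{|r-1|\leq b\}$ to $\Psi[t_0]$ on $\{|r-1|\geq2b\}$. The resulting data tend to $\tilde\Psi[t_0]$ in $H^6\times H^5$ as $\eps\to0$. By Proposition \ref{local}, their solution $\hat\Psi$ is smooth and hyperbolic for $|t|\leq|t_0|$, and
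\begin{equation}\label{ext}
\Psi=\hat\Psi\ \text{ on }\Omega\cap\{t<T\},\qquad \|\hat\Psi-\Psi_*\|_{C^4(\Omega)}\to0\ \text{ as }\eps\to0.
\end{equation}
Here we used the embedding $H^6(\R^3)\subset C^4$, and the equation to control time derivatives.

Define $R$ by \eqref{flow} with $R(t_0,\sigma)=R_*(t_0,\sigma)$ for $|\sigma|\leq a$. The constraint $c_2=0$ gives $|v|\leq1$, and likewise $|v_*|\leq1$. Hence, for $|t|\leq|t_0|$ and $t<T$,
\[
|R(t,\pm a)-R_*(0,\pm a)|\leq3|t_0|<b.
\]
So the curves $\sigma=\pm a$, and everything outside the strip between them, lie in $\Omega$.

\begin{lemma}\label{boot}
The hypotheses of Proposition \ref{apriori} hold on $[t_0,t_1]\times[-a,a]$ whenever $t_0<t_1<T$ and $t_1\leq|t_0|$. Moreover, $T\leq|t_0|$.
\end{lemma}

\begin{proof}
The quantity $\pa_t^jY$ is a smooth function of the derivatives of $\Psi$ of order at most $j+1$, evaluated at $(t,R)$. At $t=t_0$ we also have $w=(1+|\pa_r\Psi|^2)\,\pa_\sigma R_*$. The closeness of the data and \eqref{ext} therefore imply, for small $\eps$, that (b) holds and that $|J(t_0,\cdot)-J_0|\leq\theta/2$. Since $\Psi$ is smooth for $t<T$, we have $\ell>0$. As long as $|J-J_0|\leq\theta$, estimate \eqref{holder} improves this bound to
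\[
|J-J_0|\leq\tfrac12\theta+C(2|t_0|)^{1/6}\leq\tfrac34\theta.
\]
The first claim follows by continuity.

Suppose that $T>|t_0|$. Then \eqref{Dn} and \eqref{ndelta} hold on the closed disc $\Delta$ of radius $|t_0|$ centered at the origin of the $(t,\sigma)$-plane. For $|t_0|$ and then $\eps$ small, Lemma \ref{ref} gives $|\mb n(t_0,0)-\mb A(t_0,0)^T|\leq\theta|t_0|$. By \eqref{Dn},
\[
|\mb n(\omega)-\mb A\omega|\lesssim\theta|t_0|\qquad\text{for }\omega\in\Delta.
\]
Since $\theta$ is small, $\omega\mapsto\omega-\mb A^{-1}\mb n(\omega)$ maps $\Delta$ into itself. By Brouwer's theorem $\mb n$ has a zero in $\Delta$. By \eqref{ndelta}, this contradicts $\ell>0$.
\end{proof}

\subsection{Proof of the main result}
\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{boot}, $T$ is finite. By Proposition \ref{apriori}, $Y$ and $R$ extend to $C^{1,1}$ functions on $[t_0,T]\times[-a,a]$, and $w$ extends to a Lipschitz function. The relations \eqref{Dn} and \eqref{ndelta} persist. We have $D=2p\simeq1$ in the strip, and $D\simeq1$ outside of it by \eqref{ext}.

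By \eqref{recover} and $\pa_r=(w\ell)^{-1}\pa_\sigma$, the derivatives $\pa\Psi$ and $\pa^2\Psi$ are bounded on any part of the strip where $\ell$ is bounded below. They are also bounded in $\Omega\cap\{t<T\}$. Proposition \ref{local}(i) thus forces $\ell(T,\sigma_*)=0$ for some $\sigma_*\in(-a,a)$. Since $\mb n$ is bi-Lipschitz,
\[
|H(t,\sigma)|\simeq T-t+|\sigma-\sigma_*|.
\]
Together with \eqref{recover}, this proves (i). The function $R(T,\cdot)$ is strictly increasing and $\Phi$ is Lipschitz, so (ii) holds with $r_*:=R(T,\sigma_*)$.

For (iii), let $\mb a:=H_t(T,\sigma_*)$, $\mb b:=H_\sigma(T,\sigma_*)$ and $\bar w:=w(T,\sigma_*)$. The vectors $\mb a$ and $\mb b$ are independent by \eqref{Dn}. They are orthogonal to $N(T,\sigma_*)=-e_0$, so we regard them as imaginary quaternions. Choose $\mu\in\R$ such that $\mb c:=\mu\mb b-\mb a$ is orthogonal to $\mb b$, and write
\[
\sigma=\sigma_*+(T-t)\Big(\mu+\frac{|\mb c|}{|\mb b|}\,\xi\Big),\qquad r(t):=R\big(t,\sigma_*+\mu(T-t)\big).
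\]
For bounded $\xi$, Taylor's theorem and $R_\sigma=\frac14w|H|^2$ give
\begin{align*}
H&=(T-t)|\mb c|\Big(\frac{\mb c}{|\mb c|}+\xi\frac{\mb b}{|\mb b|}\Big)+O\big((T-t)^2\big),\\
R-r(t)&=\frac{\bar w|\mb c|^3}{4|\mb b|}(T-t)^3\big(\xi+\tfrac13\xi^3\big)+O\big((T-t)^4\big).
\end{align*}
The function $\xi\mapsto\xi+\frac13\xi^3$ has a Lipschitz inverse. So \eqref{profile} follows from \eqref{recover}, with
\[
\kappa_1=\frac{\bar w|\mb c|^3}{4|\mb b|},\qquad \kappa_2=\frac2{|\mb c|},\qquad \mb e=\Psi(T,r_*)\frac{\mb c}{|\mb c|},\qquad \mb f=\Psi(T,r_*)\frac{\mb b}{|\mb b|}.
\]
Finally, integrating \eqref{alg} at $t=T$ gives, with $\lambda=\sigma-\sigma_*$,
\[
R-r_*=\tfrac1{12}\bar w|\mb b|^2\lambda^3+O(\lambda^4),\qquad
\Phi-\Psi(T,r_*)=\tfrac14\bar w|\mb b|\lambda^2\,\mb f+O(|\lambda|^3).
\]
This is \eqref{cusp}. A translation in time completes the proof.
\end{proof}

\section{Blowup at a single point}\label{sec:point}

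The notation in this section is independent of that in Sections \ref{sec:form}--\ref{sec:nonlin}. Choose coordinates $(u^1,\dots,u^n)$ on $\Sp^n$, centered at $\bar\Psi(0,0)$, such that $\{u^3=\dots=u^n=0\}$ is a great two-sphere with latitude $u^1$ and longitude $u^2$. The substitution
\begin{equation}\label{scale}
\Psi(\eps t,\eps x)=\eps u(t,x)
\end{equation}
turns \eqref{action} into the same model with the target metric $h_{AB}(\eps u)$. It does not change $D$. The great two-sphere is the fixed point set of an isometry, so solutions with values in it solve the full system. We therefore begin with the target metric
\[
h_\eps=(du^1)^2+\cos^2(\eps u^1)(du^2)^2.
\]
We treat $\eps$ as an additional analytic variable near $0$, so that all neighborhoods and constants below are uniform in $\eps$.

\subsection{A regularized Hamiltonian system}
Let $y=(t,x')$ with $x'=(x_2,\dots,x_d)$. Greek indices refer to $y$, and $\nabla$, $\Box$ and $\langle\cdot,\cdot\rangle$ denote the Minkowski gradient, wave operator and product in these variables. We parametrize a map by
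\[
x_1=X(\sigma,y),\qquad u=U(\sigma,y).
\]
With $\nu:=dx_1-X_\alpha dy^\alpha$ and $q:=U_\sigma/X_\sigma$ we have $du=q\,\nu+U_\alpha dy^\alpha$. For small $\nabla X$, decompose $U_\alpha dy^\alpha=a\,\nu+F$, where $F$ is $\eta$-orthogonal to $\nu$. Let $G:=\eta^{-1}(F,F)$, which is a symmetric $2\times2$ matrix. Then
\[
\mc L=\tfrac12(q+a)^TM(q+a)+\mc L_0,\qquad M:=\eta^{-1}(\nu,\nu)\big[(1+\tr(h_\eps G))h_\eps-h_\eps Gh_\eps\big],
\]
where $\mc L_0$ is the Lagrangian evaluated at $F$. The quantities $M$, $a$ and $\mc L_0$ are analytic functions of $(U,\nabla X,\nabla U)$.

Introduce further unknowns $\pi\in\R^2$ and $\Theta\in\R$, and put
\[
Q:=2(\Theta+\pi\cdot a+\mc L_0),\qquad \mc C:=\tfrac12\pi^T(\adj M)\pi-\tfrac12Q\det M.
\]
We consider the system
\begin{equation}\label{ham}
X_\sigma=\det M,\qquad U_\sigma=\mc C_\pi,\qquad \pi_\sigma=\pa_\alpha\mc C_{U_\alpha}-\mc C_U,\qquad \Theta_\sigma=-\pa_\alpha\mc C_{X_\alpha}.
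\end{equation}
Its right-hand sides are analytic also where $\det M=0$. After adding $\nabla X$ and $\nabla U$ to the unknowns, it is a first-order system in Cauchy--Kovalevskaya form.

To relate \eqref{ham} to the Skyrme model, suppose that $\det M\neq0$. Then $\mc C=(\mc H-\Theta)\det M$, where
\[
\mc H=\tfrac12\pi^TM^{-1}\pi-\pi\cdot a-\mc L_0
\]
is the Legendre transform of $\mc L$ in $q$. On $\{\mc C=0\}$, the partial derivatives of $\mc C$ are $\det M$ times those of $\mc H-\Theta$. Hence \eqref{ham} together with $\mc C=0$ is equivalent to the relations
\begin{equation}\label{leg}
X_\sigma=\det M,\qquad \pi=\mc L_q,\qquad \Theta=\pi\cdot q-\mc L
\end{equation}
together with the equations
\[
\pi_\sigma+\pa_\alpha(X_\sigma\mc L_{U_\alpha})=X_\sigma\mc L_U,\qquad \Theta_\sigma=\pa_\alpha(X_\sigma\mc L_{X_\alpha}).
\]
These are the Euler--Lagrange equations of $\int X_\sigma\mc L\,d\sigma\,dy$, so they hold exactly when $u$ is a solution.

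\subsection{The local solution}
Set
\[
\delta_0(y):=-t+t^2+|x'|^2,
\]
and let $f$ be the analytic solution near $y=0$ of
\[
\pa_tf=\sqrt{1+|\nabla_{x'}f|^2-\delta_0^2},\qquad f(0,x')=0.
\]
Then $1+\langle\nabla f,\nabla f\rangle=\delta_0^2$ and $f=t+O(|y|^3)$. We solve \eqref{ham} near the origin with the data
\[
X=0,\qquad U=(0,f),\qquad \pi=(\delta_0,0),\qquad \Theta=1-\tfrac12\delta_0^2\qquad\text{at }\sigma=0.
\]
For these data, $a=0$, $M=\mathrm{diag}(\delta_0^2,1)$, $2\mc L_0=\delta_0^2-1$ and $Q=1$.

\begin{lemma}\label{sing}
For small $\eps$, the pair $(X,U)$ parametrizes a continuous map $u_\eps$ on a neighborhood of the origin in $\{t\leq0\}$ which does not depend on $\eps$. Away from the origin, $u_\eps$ is an analytic solution with
\[
D\simeq1,\qquad |\pa u_\eps|\simeq\big(|t|+|x_1|^{2/5}+|x'|^2\big)^{-1}.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: the constraint.} Near a point where $\delta_0\neq0$, the hyperplane $x_1=0$ is noncharacteristic for the original equations with the data
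\[
u=(0,f),\qquad \pa_{x_1}u=(1/\delta_0,0),
\]
because the coefficient of $\pa_{x_1}^2u$ is $M$. Let $u$ be the analytic solution. With $U=u(X,y)$, the equation $X_\sigma=\det M$ is a first-order analytic equation for $X$, which we solve with $X(0,y)=0$. Defining $\pi$ and $\Theta$ by \eqref{leg}, we obtain a solution of \eqref{ham} with our data and with $\mc C=0$. By uniqueness and analytic continuation, $\mc C=0$ in a full neighborhood of the origin.

By uniqueness, the solution is also invariant under $(\sigma,x_1,u^1)\mapsto(-\sigma,-x_1,-u^1)$. In particular, $X_\sigma$, $q^1$ and $a^1$ are even in $\sigma$.

\emph{Step 2: the Jacobian is a square.} Define the analytic functions
\[
\delta:=M_{22}\pi_1-M_{12}\pi_2,\qquad \Gamma:=M_{22}Q-\pi_2^2.
\]
At $\sigma=0$ they equal $\delta_0$ and $1$. Since $M_{22}\,\pi^T(\adj M)\pi=\delta^2+\pi_2^2\det M$, the constraint $\mc C=0$ gives $\det M=\delta^2/\Gamma$. Solving $M(q+a)=\pi$ where $\delta\neq0$, we find
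\begin{equation}\label{square}
X_\sigma=\frac{\delta^2}\Gamma,\qquad q^1=\frac\Gamma\delta-a^1,\qquad q^2=O(|\delta|^{-1}).
\end{equation}
It follows that $\delta$ and $\Gamma$ are even in $\sigma$. By \eqref{DL}, $D=1+Q+2\mc L_0$. This function is analytic and equals $1$ at the origin.

\emph{Step 3: $\delta_{\sigma\sigma}=2$ at the origin when $\eps=0$.} For $\eps=0$ the equations are
\[
\operatorname{div}_\eta\Big[\big(1+\eta^{-1}(du^j,du^j)\big)du^i-\eta^{-1}(du^1,du^2)\,du^j\Big]=0,\qquad\{i,j\}=\{1,2\}.
\]
Where $\delta_0>0$, expand
\[
u^1=Ax_1+\tfrac16Bx_1^3+O(x_1^5),\qquad u^2=f+\tfrac12Cx_1^2+O(x_1^4),\qquad A=\delta_0^{-1}.
\]
Write $\dot\varphi:=\langle\nabla f,\nabla\varphi\rangle$ and $\beta:=\Box f$. The equation with $i=2$ at order $x_1^0$, and the equation with $i=1$ at order $x_1$, give
\[
C=-A\dot A-(1+A^2)\beta,\qquad
\delta_0^2B=3\dot AC-A\dot C+\beta AC+\ddot A+\beta\dot A+\Box\delta_0.
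\]
Substituting the first formula into the second, we obtain
\[
\delta_0^2B=A^2\ddot A-2A\dot A^2-2\beta A^2\dot A+O(\delta_0^{-3})=-\big(\ddot\delta_0-2\beta\dot\delta_0\big)\delta_0^{-4}+O(\delta_0^{-3}).
\]
On the other hand, $\pa_{x_1}=X_\sigma^{-1}\pa_\sigma$. So \eqref{square} and evenness give, at $\sigma=0$,
\[
B=\delta_0^{-4}\pa_\sigma^2q^1=-\delta_{\sigma\sigma}\,\delta_0^{-6}+O(\delta_0^{-5}).
\]
Compare the two expressions and let $y\to0$. Since $f=t+O(|y|^3)$, we have $\beta(0)=0$ and $\ddot\delta_0(0)=\pa_t^2\delta_0(0)=2$. Hence $\delta_{\sigma\sigma}(0)=2$.

\emph{Step 4: conclusion.} By evenness, $\delta=\delta_0+\kappa\sigma^2$ with $\kappa$ analytic in $(\sigma,y,\eps)$. By Step 3, $\kappa=1$ at the origin. For $t\leq0$ and small $(\sigma,y,\eps)$ it follows that
\[
\delta\simeq|t|+|x'|^2+\sigma^2,\qquad |X|\simeq|\sigma|\delta^2,\qquad\text{and hence}\qquad \delta\simeq|t|+|x'|^2+|X|^{2/5}.
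\]
Thus $(\sigma,y)\mapsto(X,y)$ is a homeomorphism between neighborhoods of the origin in $\{t\leq0\}$, and an analytic diffeomorphism away from the origin. Finally, $|\pa u_\eps|\simeq\delta^{-1}$ by \eqref{square}.
\end{proof}

\subsection{Proof of Theorem \ref{point}}
Let $\bar u_\eps$ be the rescaling \eqref{scale} of $\bar\Psi$. On bounded sets it is hyperbolic and depends smoothly on $\eps\in[0,\eps_0]$. Choose $\rho$ so that Lemma \ref{sing} applies for $-\rho\leq t\leq0$ and $|x|\leq4\rho$. By Lemma \ref{glue}, there are admissible data at $t=0$, depending smoothly on $\eps\in[0,\eps_0]$, which
\begin{itemize}
\item equal $u_\eps[0]$ for $\rho\leq|x|\leq2\rho$,
\item equal $\bar u_\eps[0]$ for $3\rho\leq|x|\leq4\rho$,
\item vanish for $|x|\leq\rho/2$ and for $|x|\geq5\rho$.
\end{itemize}
These data and the target metrics $h_{AB}(\eps u)$ form compact families in $C^\infty$. The local theory of Appendix \ref{app} therefore gives smooth hyperbolic solutions $\hat u_\eps$ on a common interval $[-\tau,0]$, $0<\tau\leq\rho/4$, with all derivatives bounded uniformly in $\eps$.

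By Proposition \ref{local}(ii), $\hat u_\eps=u_\eps$ near $|x|=\frac32\rho$, and $\hat u_\eps=\bar u_\eps$ near $|x|=\frac72\rho$. We use $u_\eps$ inside the first sphere, $\hat u_\eps$ between the two spheres, and the rescaled background outside the second. Let $\Psi_\eps$ be the map obtained by undoing \eqref{scale}. Properties (i) and (ii) follow from the construction and Lemma \ref{sing}. The difference of the data at $t=-\eps\tau$ has the form
\[
\big(\eps\varphi_\eps(x/\eps),\ \chi_\eps(x/\eps)\big),
\]
where $\varphi_\eps$ and $\chi_\eps$ are supported in $\{|x|\leq4\rho\}$ and uniformly bounded in every $C^m$. This proves (iii). \qed

\appendix
\section{Proof of Proposition \ref{local}}\label{app}

We regard $\Sp^n$ as the fixed point set of the inversion in $(\R^{n+1}\setminus\{0\},|z|^{-2}dz^2)$ and work with this larger target, which has global coordinates. By uniqueness, solutions whose data lie in $T\Sp^n$ remain in $\Sp^n$.

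Write $F_\mu=\pa_\mu\Psi$, so that $\mc L=\frac12F_\mu\cdot F^\mu+\frac14(F_\mu\wedge F_\nu)\cdot(F^\mu\wedge F^\nu)$. The Hessian of $\mc L$ with respect to $F$, evaluated in the direction $G$, is $\mc Q(G)+(F^\mu\wedge F^\nu)\cdot(G_\mu\wedge G_\nu)$, where
\[
\mc Q(G):=G_\mu\cdot G^\mu+\tfrac12W_{\mu\nu}\cdot W^{\mu\nu},\qquad W_{\mu\nu}:=F_\mu\wedge G_\nu+G_\mu\wedge F_\nu.
\]
The coefficients of the additional term are antisymmetric in $\mu,\nu$ and do not contribute to the principal part. Hence the equations have the form
\[
\mc Q^{\mu\nu}(\Psi,\pa\Psi)\,\pa_\mu\pa_\nu\Psi=\mc N(\Psi,\pa\Psi),\qquad (\mc Q^{\mu\nu})^T=\mc Q^{\nu\mu}.
\]
Let $\mc X=\pa_t+\mathsf v^i\pa_i$ with $\mathsf v$ as in \eqref{hyp}. Then $g(\mc X,\mc X)<0$, so $\mc X$ is timelike for $\eta$. The Lorentz invariant form $\mc Q$ has two sign properties.
\begin{enumerate}[(1)]
\item If $G=\xi\otimes b\neq0$ with $\xi$ timelike, then $\mc Q(G)<0$. Indeed, in a frame with $\xi\parallel dt$ we have $G_i=0$ and $W_{ij}=0$.
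\item If $G\neq0$ and $G(\mc X)=0$, then $\mc Q(G)>0$. Indeed, in the rest frame of $\mc X$ we have $|F_0|<1$, $G_0=0$ and $W_{0i}=F_0\wedge G_i$. Therefore $\mc Q(G)\geq(1-|F_0|^2)\sum_i|G_i|^2$.
\end{enumerate}

Given admissible data, let $\mathsf v(x)$ minimize the left-hand side of \eqref{hyp}. It is smooth and compactly supported, and \eqref{hyp} holds with this $\mathsf v$ for all nearby values of $(\Psi,\pa\Psi)$. Express $\mc Q$ in the frame $(\mc X,\pa_i)$, and take $\Psi$, $\psi_0=\mc X\Psi$ and $\psi_i=\pa_i\Psi$ as unknowns. Up to terms of order zero, the equations become
\[
\mc X\Psi=0,\qquad
-\mc Q^{00}\mc X\psi_0-(\mc Q^{0i}+\mc Q^{i0})\pa_i\psi_0-\mc Q^{ij}\pa_i\psi_j=0,\qquad
\mc Q^{ij}(\mc X\psi_j-\pa_j\psi_0)=0.
\]
By (1) and (2) this system is symmetric hyperbolic, and the relations $\psi_i=\pa_i\Psi$ propagate along $\mc X$. Quasilinear symmetric hyperbolic systems are locally well posed in $H^m$ for $m>\frac d2+1$, with continuous dependence on the data. Smooth solutions persist as long as they stay bounded in $C^1$ and take values in a compact subset of the region of hyperbolicity; see \cite{Ka} and \cite[Chapter 2]{Ma}.

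This gives local existence, and (iii) follows by covering $[0,T']$ with finitely many short intervals. Suppose that $T<\infty$ and that $|\pa\Psi|+|\pa^2\Psi|+D^{-1}$ is bounded. The minimizing vector field satisfies $g(\mc X,\mc X)=-D/\det(g_{ij})\leq-c<0$, and $g$ is uniformly Lipschitz. So the vector field chosen at a time sufficiently close to $T$ satisfies \eqref{hyp} uniformly up to $T$, and the solution continues. This proves the criterion in (i).

For (ii), let $\mc X$ be the minimizing vector field of the hyperbolic solution, and evaluate $\mc Q$ on that solution. The difference $\varphi$ of the two solutions satisfies $|\mc Q^{\mu\nu}\pa_\mu\pa_\nu\varphi|\lesssim|\varphi|+|\pa\varphi|$. Hence the current
\[
j^\mu:=\tfrac12\mc X^\mu\big(\mc Q(d\varphi)+|\varphi|^2\big)-(\mc X\varphi)^T\mc Q^{\mu\nu}\pa_\nu\varphi
\]
has divergence $O(|\varphi|^2+|\pa\varphi|^2)$. If $\xi(\mc X)=1$, write $d\varphi=\xi\otimes\mc X\varphi+G$, so that $G(\mc X)=0$. Then
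\[
2\xi_\mu j^\mu=\mc Q(G)-\mc Q(\xi\otimes\mc X\varphi)+|\varphi|^2.
\]
By (1) and (2), this is positive definite for $\xi=dt$, and it is nonnegative for null $\xi$ by continuity. The divergence theorem on the cone and Gr\"onwall's inequality give $\varphi=0$. \qed

\end{document}
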